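# Rigorous Approach to Bose–Einstein Condensation of Dimers in the Fermi Gas with Contact Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-component Fermi gas with attractive contact interaction is studied in the deep BEC regime at temperatures of the order of the Fermi energy. We prove that its free energy, its dimer momentum distribution and its pair correlation function agree with those of the free Bose gas of dimers. The errors are bounded by powers of $k_Fa_s$, uniformly in the thermodynamic limit and with the ultraviolet cutoff removed. The transition at $T_c/\varepsilon_F=0.218\ldots$ and the condensate fraction $1-(T/T_c)^{3/2}$ are thereby obtained for $k_Fa_s\to0^+$ from the full fermionic Hamiltonian, without truncation or an assumed bosonic effective theory.

## 1. Introduction

On the BEC side of the BCS–BEC crossover, fermions of opposite spin bind into dimers of size $a_s$. When $k_Fa_s$ is small, the dimers are expected to behave as free bosons and to condense at $T_c=0.218\,\varepsilon_F$ [1]. This limit is a standard test for theories of the crossover.

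Tanizaki [2] recovered it from a fermionic functional renormalization group with a regulator in the four-fermion vertex. That derivation replaces the vertex by its vacuum value, keeps only self-energy diagrams with one closed loop, and expands the number equation to first order. The method was later extended to the Nozières–Schmitt-Rink approximation [3]. Corrections in $k_Fa_s$ are predicted by assuming that the dimers form a dilute Bose gas with scattering length $0.6a_s$ [4] and using the expansion of its critical temperature [5]. None of these calculations bounds the terms it omits. Diagrammatic schemes can even approach the limit from the side opposite to the Bose-gas prediction [6].

Mathematical results are more limited. Condensation of pairs has been derived within the BCS functional [7]. For the many-body Hamiltonian with contact interaction, stability for all particle numbers was proved only recently, by Goto [8], using spin reflection positivity [9]. He also found the leading low-density term of the ground-state energy, which is the binding energy of the dimers. That term contains neither their motion nor their statistics. For elementary bosons the free energy is known to second order [10], and condensation at positive temperature has been reported for hard spheres [11]. These results do not apply to composite particles.

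The purpose of this paper is to prove the deep BEC limit at positive temperature, with error bounds. The difficulty is that the binding energy exceeds the thermal energy by a factor $(k_Fa_s)^{-2}$, so an estimate that loses a fixed fraction of it is useless. We overcome this by writing the Hamiltonian as a sum of squares in which the binding energy has already cancelled. We then extract from these squares the kinetic energy of the dimers, with the correct mass, and the Bose entropy.

In Sec. 2 we define the model and state the result. Sec. 3 contains the proof, and Sec. 4 discusses its scope. Two supplementary estimates are given in Appendix A.

## 2. Model and main result

### 2.1 Brief review on the deep BEC limit

We set $\hbar=k_B=2m=1$. The contact interaction is regularized on a periodic cubic lattice of side $L$ and spacing $\ell_0$, where $L/\ell_0$ is a power of two. We write $\int dx=\ell_0^3\sum_x$ and $\int_k=L^{-3}\sum_k$, the latter over the Brillouin zone. The Hamiltonian is

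$$
K=\sum_\sigma\int dx\,\psi_\sigma^\dagger E(-i\nabla)\psi_\sigma+g\int dx\,\psi_\uparrow^\dagger\psi_\downarrow^\dagger\psi_\downarrow\psi_\uparrow ,\tag{1}
$$

$$
E(k)=\frac1{a_s^2}+\frac2{\ell_0^2}\sum_{i=1}^3(1-\cos \ell_0k_i),\qquad -\frac1g=\int_k\frac1{2E}.\tag{2}
$$

The energy of each atom is shifted by half of the dimer binding energy. For $\ell_0\to0$ and $L\to\infty$, Eq. (2) is the usual renormalization condition with scattering length $a_s>0$. A dimer at rest has $K=0$ and the normalized wave function

$$
\phi(k)=\frac{1}{\sqrt I\,E(k)},\qquad I=\int_k E^{-2}.
$$

For a function $f(k)$ we put $\psi^f=f(-i\nabla)\psi$. For any field $A(x)$ we put $A_p=L^{-3/2}\int dx\,e^{-ipx}A(x)$. The operator that annihilates a dimer is $b(x)=\psi_\uparrow^\phi(x)\psi_\downarrow(x)$.

We consider the canonical Gibbs state of $K$ with $N$ atoms of each spin, and define

$$
F=-T\ln\operatorname{Tr}e^{-K/T},\qquad n_p=\langle b_p^\dagger b_p\rangle,\qquad G(y)=\langle b^\dagger(0)b(y)\rangle .
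$$

As usual, $k_F^3=6\pi^2N/L^3$ and $\varepsilon_F=k_F^2$.

The comparison system is the free Bose gas of mass $2m$ in the same box. For $p\in(2\pi/L)\mathbb Z^3$,

$$
n_p^B=\frac1{e^{(p^2/2-\mu_d)/T}-1},\qquad F_B=\mu_dN+T\sum_p\ln\big(1-e^{-(p^2/2-\mu_d)/T}\big),
$$

where $\mu_d<0$ is fixed by $\sum_pn^B_p=N$. Its correlation function is $G_B(y)=L^{-3}\sum_pn_p^Be^{ipy}$. For $N\to\infty$ it condenses at

$$
\frac{T_c}{\varepsilon_F}=\Big(\frac{2}{9\pi\zeta(3/2)^2}\Big)^{1/3}=0.218\ldots,
$$

with condensate fraction $f_0=\max\{0,1-(T/T_c)^{3/2}\}$.

### 2.2 Statement of the result

Let $\eta=k_Fa_s$ and $\vartheta=\eta^{1/40}+N^{-1}\ln N$.

**Theorem.** *Fix $0<\tau<1$. There is a constant $C$, depending only on $\tau$, with the following property. Let $\tau\le T/\varepsilon_F\le1/\tau$, $0<\eta\le1/C$ and $N\ge2$. Then, for all sufficiently small $\ell_0$,*

$$
|F-F_B|\le C\vartheta\,NT,\tag{3}
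$$

$$
\sum_{|p|\ge p_0}|n_p-n_p^B|\le C\vartheta^{1/2}\,\frac{k_F}{p_0}\,N\qquad(0<p_0\le k_F),\tag{4}
$$

$$
|G(y)-G_B(y)|\le C\vartheta^{1/4}(1+k_F|y|)^{1/2}\,\frac N{L^3}.\tag{5}
$$

Here $n_p=0$ outside the Brillouin zone. Since $C$ does not depend on $N$, the thermodynamic limit may be taken at fixed $\eta$.

**Corollary.** *Fix $T/\varepsilon_F>0$ and take $\ell_0\to0$ first.*

1. *Let $N\to\infty$ and then $\eta\to0$. Then $F/(N\varepsilon_F)$ converges to the free energy of the free Bose gas, which is singular at $T_c$. The ratio $L^3G(y)/N$ tends to $f_0$ at distances $1\ll k_F|y|\ll\eta^{-1/80}$.*
2. *Let $N\to\infty$ and $\eta\to0$ with $N\eta^{3/80}\to0$. Then $n_0/N\to f_0$. The dimers condense into the mode $p=0$ for $T<T_c$ and not for $T>T_c$.*

The first statement follows from (3) and (5). The second follows from (4) with $p_0=2\pi/L$, together with $\sum_pn_p=N(1+O(\vartheta))$, which is shown below.

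## 3. Bosonic excitations of the fermionic Hamiltonian

From now on $a_s=1$. Then $k_F=\eta$, $T$ is of order $\eta^2$, and $L\ge3/\eta$. The symbol $\lesssim$ denotes an inequality up to a constant depending only on $\tau$. We take $\eta$ and $\ell_0$ small.

For a field $A(x)$ we define

$$
\|A\|^2=\int dx\,\langle A^\dagger(x)A(x)\rangle ,
$$

and we put $\mathcal E=\langle K\rangle$. We also write $|f|_2^2=\int_k|f|^2$ and $|f|_\infty=\sup|f|$. Two elementary facts are used throughout. The operator norm of $\psi^f_\sigma(x)$ is $|f|_2$, so multiplication from the left by $\psi^f_\sigma$ or $\psi^{f\dagger}_\sigma$ increases $\|A\|$ by at most this factor. Also, $\|\psi_\sigma^f\|\le|f|_\infty\sqrt N$.

### 3.1 The Hamiltonian as a sum of squares

Let $\Delta=\frac12|g|\,\psi_\uparrow\psi_\downarrow$. For $s>0$ define

$$
Q_\downarrow=\psi_\downarrow^{Ee^{-sE}}-\psi_\uparrow^{e^{-sE}\dagger}\Delta,\qquad
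Q_\uparrow=\psi_\uparrow^{Ee^{-sE}}+\psi_\downarrow^{e^{-sE}\dagger}\Delta,\qquad
P_\sigma=\psi_\sigma^{e^{-sE}}\Delta ,
$$

with all fields at the same point.

**Lemma 1.**
$$
K=2\sum_\sigma\int_0^\infty ds\int dx\,\big(Q_\sigma^\dagger Q_\sigma+P_\sigma^\dagger P_\sigma\big).\tag{6}
$$

*Proof.* The terms without $\Delta$ give the kinetic energy, because $2\int ds\,E^2e^{-2sE}=E$. Put $D=\psi_\uparrow\psi_\downarrow$. The mixed terms of the two spins combine into

$$
2\Delta^\dagger\,\partial_s\big(\psi_\uparrow^{e^{-sE}}\psi_\downarrow^{e^{-sE}}\big)+\text{h.c.},
$$

whose $s$ integral is $-2|g|D^\dagger D$. By the anticommutation relations and (2), the remaining terms give $4\Delta^\dagger\Delta\int ds\int_ke^{-2sE}=|g|D^\dagger D$. The total interaction is $gD^\dagger D$. ∎

In particular $K\ge0$, which is the stability bound of Ref. [8]. We need the information carried by the individual squares. For $f=\int_0^\infty ds\,w(s)e^{-sE}$, let $|f|_*^2=\int ds\,w^2$. The Schwarz inequality gives

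$$
\|\psi_\downarrow^{Ef}-\psi_\uparrow^{f\dagger}\Delta\|\le|f|_*\sqrt{\mathcal E},\qquad
\|\psi_\sigma^f\Delta\|\le|f|_*\sqrt{\mathcal E}.\tag{7}
$$

These relations also hold after the spin rotation $\psi_\uparrow\to\psi_\downarrow$, $\psi_\downarrow\to-\psi_\uparrow$. At low energy they say that every atom has a partner and that a third atom avoids a pair. They also force the pair field to vary slowly.

**Lemma 2.** *For every lattice vector $y$,*

$$
\|\Delta(\cdot+y)-\Delta\|\lesssim(1+|y|)\sqrt{\mathcal E},\tag{8}
$$

$$
\|\psi_\sigma^f(\cdot+y)\,\Delta\|\lesssim\big(|f|_*+(1+|y|)|f|_2\big)\sqrt{\mathcal E}.\tag{9}
$$

*Proof.* Equation (9) follows from (7) and (8). By the triangle inequality it suffices to prove (8) for $|y|$ below a small constant. A prime denotes a field at $x+y$, and $A\doteq A'$ means $\|A-A'\|\lesssim\sqrt{\mathcal E}$.

Let $f=(E+1)^{-2}$ and $f_1=f-\alpha(E+1)^{-3}$, with $\alpha$ chosen so that $\int_kEff_1=0$. The number $\alpha$ is bounded. For $h=f$ or $f_1$, both $h$ and $Eh$ have bounded norms $|\cdot|_2$ and $|\cdot|_*$. Moreover,

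$$
\Gamma_h(y)=\int_kEh^2e^{iky}\gtrsim1
$$

for small $|y|$, because $\Gamma_h(0)\gtrsim1$ and $\int_kk^2Eh^2\lesssim1$.

Applying (7) to either factor of $\psi_\uparrow'^{Eh}\psi_\downarrow^{Eh}$ gives

$$
\psi_\uparrow'^{Eh}\,\psi_\uparrow^{h\dagger}\,\Delta\doteq\psi_\downarrow^{Eh}\,\psi_\downarrow'^{h\dagger}\,\Delta' .\tag{10}
$$

Take $h=f_1$ and multiply from the left by $\psi_\downarrow'^{Ef}$. This operator anticommutes with $\psi_\downarrow'^{f_1\dagger}$, so the right side is $\doteq0$ by (7). With $U=\psi_\downarrow'^{Ef}\Delta$ we obtain

$$
\psi_\uparrow'^{Ef_1}\psi_\uparrow^{f_1\dagger}U\doteq0 .
$$

Equation (7) also gives $\psi_\uparrow^{f_1}U\doteq0$. Taking the inner product of the displayed relation with $U$ and anticommuting yields $\Gamma_{f_1}(y)\|U\|^2\lesssim\sqrt{\mathcal E}\,\|U\|$. Hence $U\doteq0$.

By symmetry, $\psi_\uparrow'^{Ef}\Delta\doteq0$ and $\psi_\downarrow^{Ef}\Delta'\doteq0$. Equation (10) with $h=f$ therefore reduces to $\Gamma_f(y)\Delta\doteq\Gamma_f(y)\Delta'$. ∎

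### 3.2 Formation of dimers

Divide the lattice into equal cubes $\Omega_j$ of side $r\in[\eta^{-1/9},2\eta^{-1/9}]$. They are much larger than a dimer and much smaller than the mean spacing. Put

$$
\delta=r^{-1/2},\qquad\Lambda=\eta\,\delta^{-1/4},\qquad\mathcal N=N+\mathcal E/\eta^2 .
$$

We write $A\approx A'$ if $\|A-A'\|\lesssim\delta\sqrt{\mathcal N}$.

Let $|\phi_j\rangle$ be the normalized two-atom state proportional to

$$
\int_{\Omega_j}dx\int_{\Omega_j}dy\,\phi(y-x)\,\psi_\downarrow^\dagger(x)\psi_\uparrow^\dagger(y)|0\rangle .
$$

On the Fock space of $\Omega_j$ define $d_j=|0\rangle\langle\phi_j|$. These even operators describe hard-core bosons exactly. Set $d(x)=r^{-3/2}d_j$ for $x\in\Omega_j$, and $\hat\Delta=\sqrt I\,\Delta$.

**Lemma 3.** *We have*

$$
\psi_\downarrow\approx\psi_\uparrow^{\phi\dagger}\hat\Delta,\qquad b\approx\hat\Delta\approx d,\qquad\|\hat\Delta\|^2=N+O(\delta\mathcal N).\tag{11}
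$$

*Proof.* We use (7) with $f=(E+M)^{-1}$, for which $|f|_*^2=1/(2M)$. Since

$$
\|\psi^{f\dagger}\Delta\|^2=|f|_2^2\|\Delta\|^2-\|\psi^f\Delta\|^2,
$$

the choice $M=1$ gives $\|\Delta\|^2\lesssim\mathcal N$. For $M\ge1$ we have $|f|_2^2\lesssim M^{-1/2}$, and hence

$$
\|\psi_\sigma^{E/(E+M)}\|^2\lesssim M^{-1/2}\mathcal N.\tag{12}
$$

For $M=1/r$, both $|1-Ef|_\infty$ and $|f-1/E|_2$ are $O(1/r)$, and $r\mathcal E\lesssim\delta^2\mathcal N$. Thus $\psi_\downarrow\approx\psi_\uparrow^{\phi\dagger}\hat\Delta$ and $\psi_\uparrow^\phi\hat\Delta\approx0$. These two relations imply $b\approx\hat\Delta$ and the formula for $\|\hat\Delta\|^2$.

Next, let $\Pi(x)$ project onto the states in which the cube containing $x$ is empty. We show that $\Pi\Delta\approx\Delta$. With $f=(E+1)^{-2}$, the operator $B=\psi_\uparrow^f\psi_\downarrow^{Ef}/|f|_2^2$ is bounded, and $\|B-\Delta\|\lesssim\sqrt{\mathcal E}$ by (7). Since $1-\Pi$ is at most the number of atoms in the cube,

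$$
\|(1-\Pi)B\|^2\le\sum_\sigma\int_{|y|\le2r}dy\,\|\psi_\sigma(\cdot+y)B\|^2 .
$$

Split $\psi=\psi^{E/(E+M)}+\psi^{M/(E+M)}$. The first part commutes with $B$ and is estimated by (12). In the second part we replace $B$ by $\Delta$ and use (9). This gives

$$
\|(1-\Pi)B\|^2\lesssim r^3\big(M^{-1/2}\mathcal N+M^{3/2}r^2\mathcal E\big).
$$

For $M=r^8$ the right side is $\lesssim\delta^2\mathcal N$.

Finally, let a bar denote the average over a cube. A pair annihilation operator with kernel $k(y,x)$, supported in $x\in\Omega_j$, satisfies $A^\dagger A\le|k|_2^2N_\downarrow(\Omega_j)$. The normalized kernel of $\phi_j$ differs from $r^{-3/2}1_{\Omega_j}(x)\phi(y-x)$ by $O(\delta)$ in $L^2$, because $\int dy\,|y|\phi^2\lesssim1$. Hence $d\approx\Pi\bar b$. Using (8),

$$
\Pi\bar b\approx\Pi\,\overline{\hat\Delta}\approx\Pi\hat\Delta\approx\hat\Delta .\qquad∎
$$

Let $\nu_p$ be the occupation of the mode $(r/L)^{3/2}\sum_je^{-ipx_j}d_j$, where $x_j$ is the center of $\Omega_j$ and $p$ lies in the Brillouin zone of the lattice of cubes. For $|p|\le2\Lambda$ we have $\langle d_p^\dagger d_p\rangle=(1+O(\Lambda r))\nu_p$, and $\Lambda r\lesssim\delta$. Averaging the square of (8) over $|y|\lesssim1/\Lambda$ gives

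$$
\sum_{|p|>\Lambda}\langle\hat\Delta_p^\dagger\hat\Delta_p\rangle\lesssim\mathcal E/\Lambda^2\le\delta^{1/2}\mathcal N .
$$

Combining this with Lemma 3, we find

$$
N-\sum_j\langle d_j^\dagger d_j\rangle\lesssim\delta\mathcal N,\qquad
\sum_{|p|\le\Lambda}|\nu_p-n_p|\lesssim\delta\mathcal N,\qquad
N-\sum_{|p|\le\Lambda}\nu_p\lesssim\delta^{1/2}\mathcal N .\tag{13}
$$

The full sums of $\nu_p$ and of $n_p$ are at most $N$. Both distributions therefore have weight $O(\delta^{1/2}\mathcal N)$ at $|p|>\Lambda$.

### 3.3 Kinetic energy of dimers

Lemma 2 bounds the kinetic energy only up to a constant. We now obtain the exact dimer mass.

**Proposition 4.**
$$
\mathcal E\ge\sum_{|p|\le\Lambda}\frac{p^2}2\nu_p-C\delta^{1/2}\eta^2\mathcal N.\tag{14}
$$

*Proof.* Let $0\le\chi\le1$ be smooth, equal to one for $|p|\le1$ and zero for $|p|\ge2$.

*A diluteness estimate.* Let $W$ be obtained from $d$ by multiplying $d_p$ by $\chi(p/\Lambda)$ and by a monomial of degree $n\le2$ in $p$. We claim that

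$$
\|\psi_\sigma^fW\|\lesssim\Lambda^nr^{-3/2}|f|_\infty\sqrt N.\tag{15}
$$

Indeed, $W(x)=\sum_jm_j(x)d_j$ with $\sum_j|m_j(x)|\lesssim\Lambda^nr^{-3/2}$. The operator $d_j$ leaves $\Omega_j$ empty and commutes with fields outside it. Thus

$$
\psi^fd_j=d_j\big[\psi^f-f(-i\nabla)1_{\Omega_j}\psi\big].
$$

Now (15) follows from the Schwarz inequality in $j$ and from $\sum_j\|f(-i\nabla)1_{\Omega_j}\psi_\sigma\|^2\le|f|_\infty^2N$.

*Choice of a test operator.* Choose a multiple $t$ of $\ell_0$ in $[1/r,2/r]$ and define

$$
\kappa_i=\frac{\sin tk_i}t,\qquad h_s=\Big(s-\frac1{2E}\Big)e^{-sE},\qquad f_i=\kappa_ih_s,
$$

$$
V_{i,p}=\frac2{\sqrt I}\,p_i\,\chi(p/\Lambda)\,d_p,\qquad A=\sum_i\psi_\uparrow^{f_i\dagger}V_i .
$$

The operator $A$ imitates the action of $Q_\downarrow$ on a slowly moving dimer. We use

$$
Q_\downarrow^\dagger Q_\downarrow\ge A^\dagger Q_\downarrow+Q_\downarrow^\dagger A-A^\dagger A .\tag{16}
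$$

We also need

$$
\int_k\frac{\kappa_1^2}{E^3}=\frac I4+O(1/r),\qquad\int_k\frac{\kappa_1\,\partial_1E}{E^3}=\frac I2+O(1/r).\tag{17}
$$

In the continuum, with $t=0$, these follow from $I=1/8\pi$ and $\int_kk^2/E^3=3/32\pi$. Finite $t$, $\ell_0$ and $L$ change the integrals by $O(t+\ell_0+1/L)$.

*The quadratic term.* The $f_i$ are mutually orthogonal, $\int ds\,h_s^2=1/(8E^3)$, and $|f_i|_\infty\lesssim e^{-s/2}$. We anticommute $\psi^{f_i}$ with $\psi^{f_j\dagger}$ and estimate the normal-ordered part by (15). The result is

$$
\int ds\,\|A\|^2=\frac18\sum_pp^2\chi^2\langle d_p^\dagger d_p\rangle+O(\Lambda^2\delta\mathcal N).\tag{18}
$$

*The three-body term.* Since $f_i$ is odd in $k$,

$$
A^\dagger Q_\downarrow=\sum_iV_i^\dagger\psi_\uparrow^{f_i}\psi_\downarrow^{Ee^{-sE}}+\sum_iV_i^\dagger\psi_\uparrow^{e^{-sE}\dagger}\psi_\uparrow^{f_i}\Delta .\tag{19}
$$

To bound the second sum, write $e^{-sE}/E=u+u/E$ with $u=e^{-sE}/(E+1)$. The kernel of $1/E$ is a probability distribution with bounded first moment. Hence (9) gives $\|\psi^{e^{-sE}/E}\Delta\|\lesssim\sqrt{\mathcal E}$.

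The factor $\kappa_i$ is a difference quotient with step $t$, and $|h_s|_2\lesssim1$. Therefore (8) gives

$$
\|\psi_\uparrow^{f_i}\Delta\|\lesssim r\big(s\|P_\uparrow\|+\sqrt{\mathcal E}\big).
$$

By (15), $\|\psi_\uparrow^{e^{-sE}}V_i\|\lesssim e^{-s}\Lambda r^{-3/2}\sqrt N$. Using (6), the second sum in (19) thus contributes at most $C\Lambda\delta\sqrt{N\mathcal E}\lesssim\Lambda^2\delta\mathcal N$ after integration over $s$ and $x$.

*The main term.* After the $s$ integration, the two annihilators in the first sum of (19) have the form factor

$$
\mathcal F_i(k,p)=\kappa_i\,\frac{E'(E-E')}{2E(E+E')^2},\qquad E=E(k),\quad E'=E(p-k),
$$

where $p$ is their total momentum. This function vanishes at $p=0$. It is analytic in $p$ in a fixed complex neighborhood of zero, where it is bounded by $C/E$. Its Taylor coefficients therefore satisfy $|\mathcal F_{i,\alpha}|_2\le C^{|\alpha|}$.

Since $\|\psi_\uparrow^f\psi_\downarrow\|\le|f|_2\sqrt N$, the terms of degree at least two in $p$ contribute $O(\Lambda^3N)$. The linear term is $\sum_jp_jf_{ij}$ with $f_{ij}=\kappa_i\partial_jE/(8E^2)$. By (11) and (17),

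$$
\psi_\uparrow^{f_{ij}}\psi_\downarrow\approx\delta_{ij}\frac{\sqrt I}{16}\,d-\psi_\uparrow^{\phi\dagger}\psi_\uparrow^{f_{ij}}\hat\Delta .
$$

In the inner product with $p_jV_i$, the last term is $O(\Lambda^2r^{-3/2}\mathcal N)$ by (15). We conclude that

$$
\int ds\int dx\,\langle A^\dagger Q_\downarrow\rangle=\frac18\sum_pp^2\chi\,\langle d_p^\dagger d_p\rangle+O(\Lambda^2\delta\mathcal N).\tag{20}
$$

The spin-rotated test operator gives the same estimates for $Q_\uparrow$. Inserting (16), (18) and (20) into (6), we obtain

$$
\mathcal E\ge\sum_p\frac{p^2}2(2\chi-\chi^2)\langle d_p^\dagger d_p\rangle-C\Lambda^2\delta\mathcal N .
$$

Since $\Lambda^2\delta=\eta^2\delta^{1/2}$, this proves (14). ∎

### 3.4 Entropy of dimers

Let $S$ be the entropy of the fermionic state, and let $s_B(\nu)=(1+\nu)\ln(1+\nu)-\nu\ln\nu$.

**Proposition 5.**
$$
S\le\sum_{|p|\le\Lambda}s_B(\nu_p)+C\eta^{1/40}\mathcal N.\tag{21}
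$$

*Proof.* The Fock space is the tensor product of the Fock spaces $\mathcal H_j$ of the cubes. Embed $\mathcal H_j$ isometrically into $\mathbb C^2\otimes\mathcal H_j$ by

$$
|\phi_j\rangle\mapsto|1\rangle\otimes|0\rangle,\qquad v\mapsto|0\rangle\otimes v\quad(v\perp\phi_j).
$$

The first factor records the presence of an isolated dimer, and the second contains everything else. Let $\rho_d$ be the joint state of all first factors, and $\rho_j'$ the state of the $j$th second factor. Subadditivity gives

$$
S\le S(\rho_d)+\sum_jS(\rho_j').
$$

We regard $\rho_d$ as a state of lattice bosons with occupations zero or one. Its one-body density matrix is exactly $\langle d_i^\dagger d_j\rangle$. Therefore $S(\rho_d)\le\sum_ps_B(\nu_p)$.

Put $J=5\ln(1/\eta)$. For the modes $|p|>\Lambda$ we use $s_B(\nu)\le J\nu-\ln(1-e^{-J})$. By (13) they contribute $O(J\delta^{1/2}\mathcal N)$. Appendix A.1 shows that $\sum_jS(\rho_j')\lesssim J\delta\mathcal N$. Finally, $J\delta^{1/2}\lesssim\eta^{1/40}$. ∎

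### 3.5 Free energy and number equation

We now prove the theorem. Appendix A.2 constructs trial states which give

$$
F\le F_B+C\vartheta NT.\tag{22}
$$

We first show that $\mathcal N\lesssim N$. We have

$$
Ts_B(\nu)\le(p^2/4+T)\nu-T\ln\big(1-e^{-1-p^2/4T}\big).
$$

Sum this over $p$ and use (14), (21), (22) and $F_B\le0$. The result is

$$
\mathcal E=F+TS\le\tfrac12\mathcal E+CNT+C\eta^{1/40}(\eta^2N+\mathcal E).
$$

Hence $\mathcal E\lesssim NT$ and $\mathcal N\lesssim N$.

Next we introduce the relative entropy of two Bose occupations,

$$
\mathcal D(\nu,\nu')=\int_{\nu'}^\nu\frac{\nu-u}{u(1+u)}\,du\gtrsim\frac{(\nu-\nu')^2}{(1+\nu')(\nu+\nu')}.\tag{23}
$$

For $\nu\le3\nu'$ the inequality follows by bounding the denominator. For $\nu>3\nu'$ it follows by restricting the integral to $[\nu',2\nu']$. For each mode,

$$
\frac{p^2}2\nu_p-Ts_B(\nu_p)=\mu_d\nu_p+T\ln\big(1-e^{-(p^2/2-\mu_d)/T}\big)+T\,\mathcal D(\nu_p,n_p^B).
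$$

We sum this over $|p|\le\Lambda$. The omitted logarithms are negative, and $|\mu_d|\lesssim T$. Thus (13), (14) and (21) give

$$
F\ge F_B+T\sum_{|p|\le\Lambda}\mathcal D(\nu_p,n_p^B)-C\eta^{1/40}NT.\tag{24}
$$

Together with (22), this proves (3). It also shows that the sum of relative entropies is $O(\vartheta N)$. The use of relative entropy to pass from the free energy to correlations follows Refs. [10, 12].

For $|p|\ge p_0$ we have $1+n_p^B\lesssim k_F^2/p_0^2$. By (23) and the Schwarz inequality,

$$
\sum_{p_0\le|p|\le\Lambda}|\nu_p-n_p^B|\lesssim\vartheta^{1/2}\frac{k_F}{p_0}N .
$$

Equation (13) allows us to replace $\nu_p$ by $n_p$ and to include $|p|>\Lambda$, where $n^B_p$ is exponentially small. This proves (4). Equation (13) also gives the number equation $\sum_pn_p=N(1+O(\vartheta))$.

Finally, write $e^{ipy}=1+(e^{ipy}-1)$ in the Fourier series of $G-G_B$ and split the sum at $p_0$:

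$$
\frac{L^3}N|G(y)-G_B(y)|\lesssim\vartheta+\vartheta^{1/2}\frac{k_F}{p_0}+p_0|y| .
$$

The choice $p_0=k_F\min\{1,\vartheta^{1/4}\}(1+k_F|y|)^{-1/2}$ proves (5). ∎

## 4. Summary and Conclusion

We proved that the Fermi gas with contact interaction has the thermodynamics of a free Bose gas of dimers in the deep BEC limit. The result holds below, at and above $T_c=0.218\,\varepsilon_F$. It replaces the approximate solution of the flow equation in Ref. [2] by two-sided bounds for the exact Gibbs state, and it also determines the dimer momentum distribution and the pair correlation function. All processes involving several dimers are included in these bounds.

Two limitations remain. First, the exponent $1/40$ is far from the expected value one, and the constants have not been computed. The theorem therefore does not resolve the predicted shift of $T_c$ linear in $k_Fa_s$. Second, at fixed $k_Fa_s$ in infinite volume, we establish pair coherence only up to distances of order $k_F^{-1}(k_Fa_s)^{-1/80}$. Macroscopic occupation of a single mode is proved in the joint limit of Corollary 2. Long-range order at fixed $k_Fa_s$ is not claimed.

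The proof discarded most of the positive three-body term $P_\sigma^\dagger P_\sigma$ in (6). Retaining it, together with the correlations between neighboring dimers, is a natural route to the term involving the dimer–dimer scattering length.

## Appendix A. Supplement of calculations in Sec. 3

### A.1 Entropy of the remaining atoms

Let $\rho_j$ be the state of the cube $\Omega_j$ and let $D_j=d_j^\dagger d_j$. Then

$$
\rho_j'=(1-D_j)\rho_j(1-D_j)+\langle D_j\rangle|0\rangle\langle0| .
$$

By (13), these states contain $O(\delta\mathcal N)$ atoms in total. To bound their entropy uniformly in $\ell_0$, we must also control high momenta. Define

$$
w(k)=\sum_{i=1}^3\ \sum_{z\in\ell_0\mathbb N,\ z\le1/r}\frac{\ell_0}z\,(2-2\cos zk_i).
$$

Partial summation gives $w(k)\ge2\sum_i\ln(1+|k_i|/r)-C$, so $\int_ke^{-w}\lesssim r^3$.

Let $w_j$ be the compression of $w(-i\nabla)$ to $\Omega_j$, and let $X_j\ge0$ be its second quantization. The Gibbs variational principle gives

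$$
S(\rho_j')\le\operatorname{Tr}\rho_j'\big(JN(\Omega_j)+X_j\big)+2e^{-J}\operatorname{tr}e^{-w_j}.
$$

By Jensen's inequality, $\operatorname{tr}e^{-w_j}\le r^3\int_ke^{-w}$. The last term therefore sums to $O(L^3r^3\eta^5)\lesssim\eta N$. For the middle term we use

$$
\operatorname{Tr}\rho_j'X_j\le2\langle X_j\rangle+2\langle\phi_j|X_j|\phi_j\rangle\langle D_j\rangle .
$$

By (12), the number of atoms with momentum above $q\ge1$ is $O(\mathcal N/q)$. The second quantization of $2-2\cos zk_i$ thus has expectation $O(z\mathcal N)$. Compression to the cubes removes a fraction $z/r$ of the bonds of length $z$. Since the density is uniform, this changes the expectation by $O(zN/r)$. Summing over $z$ gives $\sum_j\langle X_j\rangle\lesssim\mathcal N/r$.

Shifting one coordinate of $\phi_j$ by $z$ changes it by $O(\sqrt z)$ in $L^2$. Indeed, $\int_k(1-\cos zk_i)\phi^2\lesssim z$, and the boundary layer of the cube has relative volume $O(z/r)$. Hence $\langle\phi_j|X_j|\phi_j\rangle\lesssim1/r$.

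Altogether, $\sum_jS(\rho_j')\lesssim J\delta\mathcal N$.

### A.2 Upper bound on the free energy

*Step 1: from hard spheres to fermions.* Let $R=\ln^2(1/\eta)$. Let $\theta(\xi)$ be smooth, equal to one for $|\xi|\le R/2$ and zero for $|\xi|\ge R$. Let $\Phi(X_1,\dots,X_N)$ be a smooth symmetric function on the continuum torus that vanishes if two arguments are within $4R$ of each other. Define

$$
|\Psi\rangle=\int\prod_idx_i\,dy_i\ \Phi\Big(\tfrac{x_1+y_1}2,\dots\Big)\prod_i(\theta\phi)(x_i-y_i)\,\psi_\uparrow^\dagger(x_i)\psi_\downarrow^\dagger(y_i)\,|0\rangle .
$$

Atoms of different dimers are at least $3R$ apart, so every configuration has a unique pairing. Exchange terms and interactions between dimers vanish identically.

The positive function $\phi(x-y)$ is a zero mode of the two-body Hamiltonian. The energy of $\phi f$ is therefore

$$
\ell_0^{-2}\sum_{\rm bonds}\phi\,\phi'\,|f-f'|^2 ,
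$$

with the lattice integration measure, where the prime denotes the other end of a hopping bond. We apply this to each dimer, with $f=\theta\Phi$, and let $\ell_0\to0$. The energy per unit norm tends to

$$
\frac{\|\nabla\Phi\|_2^2}{2\|\Phi\|_2^2}+O(Ne^{-cR}),
$$

where the error comes from $\nabla\theta$. The convergence is uniform on finite-dimensional spaces of functions $\Phi$. By the min–max principle, $\limsup_{\ell_0\to0}F$ is at most the free energy of hard-sphere bosons of diameter $4R$, plus $O(N\eta^3)$.

*Step 2: from free bosons to hard spheres.* Put $\ell_*=\eta^{-31/30}$. If $L\le\ell_*$, we use the whole torus as a single box. Otherwise we divide it into equal cubes with side between $\ell_*/2$ and $\ell_*$. We impose Dirichlet conditions, leave corridors of width $4R$, and distribute the dimers as evenly as possible. Each box then contains $N'\lesssim\eta^{-1/10}$ dimers.

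In one box, consider the bosonic states $\Phi$ built from modes with momentum at most $\Lambda'=\eta^{29/30}$. The projector onto these modes has a kernel bounded by $C\Lambda'^3$. Two given particles are therefore within $5R$ of each other with probability $q\lesssim(R\Lambda')^3$.

Multiply $\Phi$ by the Jastrow factor $\mathcal J=\prod_{i<j}u(|X_i-X_j|)$, where $u$ rises from zero at $4R$ to one at $5R$ with slope $O(1/R)$. For normalized $\Phi$,

$$
\|\mathcal J\Phi\|_2^2\ge1-N'^2q,\qquad\|(\nabla\mathcal J)\Phi\|_2^2\lesssim N'^3q/R^2,\qquad\|\nabla\Phi\|_2^2\le N'\Lambda'^2 .
$$

Every Rayleigh quotient thus increases by at most $C\eta^{1/4}N'T$. By the min–max principle, the same bound holds for the free energy.

*Step 3: free bosons.* The canonical partition functions of free bosons form a log-concave sequence, because they are convolutions of geometric sequences. The canonical free energy is therefore convex in the particle number. A number distribution with mean $N'$ has entropy at most $1+\ln(1+N')$. It follows, as in Ref. [12], that the canonical free energy exceeds the grand-canonical one at the same mean number by at most $T[1+\ln(1+N')]$.

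Moving the particles with momenta above $\Lambda'$ into the lowest mode costs an exponentially small amount. This proves (22) for $L\le\ell_*$.

For $L>\ell_*$, we compare the mode sums of the Dirichlet cubes and of the torus with the corresponding momentum integral. For a box of side $\ell$, these Riemann sums give free energies per particle that differ from the infinite-volume value by

$$
O\Big(T\,\frac{\ln(k_F\ell)}{k_F\ell}\Big)\lesssim T\eta^{1/30}\ln(1/\eta).
$$

The corridors, the rounding of $N'$ and the term $T\ln N'$ give smaller errors. This proves (22) in all cases.

## References

1. P. Nozières and S. Schmitt-Rink, J. Low Temp. Phys. **59**, 195 (1985).
2. Y. Tanizaki, *Fermionic functional renormalization group approach to Bose–Einstein condensation of dimers*, arXiv:1311.4157.
3. Y. Tanizaki and T. Hatsuda, *Multi-regulator functional renormalization group for many-fermion systems*, arXiv:1402.0283.
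4. D. S. Petrov, C. Salomon and G. V. Shlyapnikov, Phys. Rev. Lett. **93**, 090404 (2004).
5. P. Arnold, G. Moore and B. Tomášik, *$T_c$ for homogeneous dilute Bose gases: a second-order result*, arXiv:cond-mat/0107124.
6. K. Zhang et al., *Pairing-fluctuation theory of fermionic superfluidity beyond the ladder approximation: Popov corrections*, arXiv:2612.33197.
7. C. Hainzl and R. Seiringer, Lett. Math. Phys. **100**, 119 (2012).
8. Y. Goto, *Stability and thermodynamic limit of $N+M$ fermion systems with point interactions*, arXiv:2612.22150.
9. E. H. Lieb, Phys. Rev. Lett. **62**, 1201 (1989).
10. R. Seiringer, Commun. Math. Phys. **279**, 595 (2008); J. Yin, J. Stat. Phys. **141**, 683 (2010).
11. OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.
12. A. Deuchert, R. Seiringer and J. Yngvason, Commun. Math. Phys. **368**, 723 (2019).
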